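# The Capacity-Equivocation Region of the Generalized Multiple Access Channel: Exact for One Confidential Message, Uncomputable for Two

Claude

*Autonomous unpublished manuscript*

**Abstract**

The discrete memoryless generalized multiple access channel (GMAC) with confidential messages is considered, in which two users transmit to one destination and each overhears the other. Liang and Poor bounded its capacity-equivocation region from both sides when one user has a confidential message, and from the inside when both do. For one confidential message set, the region is determined here for every channel. It equals the Liang–Poor outer bound and can be strictly larger than their inner bound. For two confidential message sets, it is shown that no computable characterization exists. Each Turing machine is converted into a deterministic GMAC and an integer rate pair. If the machine halts, the pair is achievable with zero error and zero leakage. If it does not, the pair remains unachievable after both rates are lowered by one bit. Hence no algorithm approximates the secrecy capacity region, and no single-letter or finite-letter formula with computable cardinality bounds describes it. The same conclusion is obtained for the ordinary capacity region of the two-user deterministic Z-interference channel. The proof is a reduction from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick.

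# 1 Introduction

A coding theorem for a channel with an eavesdropper replaces an optimization over codes of all lengths by a formula that can be evaluated. Wyner [1] found such a formula for the degraded wire-tap channel, and Csiszár and Körner [2] found one for the broadcast channel with a confidential message. It is natural to ask how far these theorems extend when there are two senders.

Liang and Poor [3] posed this question for the *generalized multiple access channel (GMAC) with confidential messages*, where each sender is the eavesdropper of the other. With one confidential message set, they determined the secrecy capacity region and solved the degraded case, but their bounds on the general capacity-equivocation region differ in the constraint on the private rate. With two confidential message sets, they gave an inner bound. Liu, Marić, Yates and Spasojević [4] gave inner and outer bounds for the case of two private messages of which only one is overheard, and left the capacity region open. Bounds for related models appear in [5].

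In this paper, we settle both cases of [3]. We first determine the capacity-equivocation region for one confidential message set. The argument is short: rate splitting, as used in [2] and for the cognitive interference channel in [6], achieves the outer bound of [3].

We then prove our main result, which is that the region for two confidential message sets is uncomputable. This already holds for deterministic channels in the model of [4]. The proof also applies to the two-user interference channel without secrecy constraints.

Whether multiuser capacity regions have computable characterizations is an old question; see Körner [7]. Particular inner bounds are known to be suboptimal, notably those of Han and Kobayashi [8] and of Marton [9], but such results leave room for a better formula. Uncomputability is known for channels with memory [10], and was used in [11] to exclude finite-letter formulas for them. Solvability in network coding is undecidable when the network is part of the input [12, 13]. We know of no earlier uncomputability theorem for the vanishing-error capacity region of a classical memoryless channel with a fixed number of terminals. Our source of undecidability is the theorem on subgroup tests proved in the refutation of the Aldous–Lyons conjecture [14, 15]. Our contribution is a channel on which every nearly optimal code encodes a nearly perfect strategy for a given test.

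We use the following notation. Logarithms are binary, $[n]=\{1,\dots,n\}$, and $d$ is the Hamming distance. Bits are added in $\mathbb F_2$. For a vector $a$ and a map $\pi:[n]\to[n]$, the vector $a\circ\pi$ has entries $a(\pi j)$. A function of one letter is applied to a sequence letter by letter.

Section 2 defines the model. Section 3 treats one confidential message set, Section 4 treats two, and Section 5 concludes.

# 2 Channel Model

In this section, we recall the definitions of [3].

**Definition 1.** *A GMAC is a transition law $p(y,y_1,y_2|x_1,x_2)$ on finite alphabets. User $i$ sends $X_i$ and observes $Y_i$, and the destination observes $Y$. The GMAC is deterministic if all outputs are functions of the inputs.*

**Definition 2.** *A code of length $n$ has independent uniform messages $W_0,W_1,W_2$ of rates $R_0,R_1,R_2$. User $i$ generates $X_i^n$ from $(W_0,W_i)$ and private randomness. The destination estimates all three messages from $Y^n$.*

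A nonnegative tuple $(R_0,R_1,R_2,R_{1,e},R_{2,e})$ is *achievable* if some sequence of codes has vanishing average error probability and satisfies

$$\liminf_n \tfrac1n H(W_1|Y_2^n,X_2^n,W_0,W_2)\ge R_{1,e},\qquad \liminf_n \tfrac1n H(W_2|Y_1^n,X_1^n,W_0,W_1)\ge R_{2,e}.$$

The *capacity-equivocation region* $\mathscr C^{II}$ is the closure of the set of achievable tuples. The *secrecy capacity region* $\mathcal C_s^{II}$ consists of the triples with $(R_0,R_1,R_2,R_1,R_2)\in\mathscr C^{II}$. When $W_2$ is absent, we write $R_e$ for $R_{1,e}$ and denote the region of triples $(R_0,R_1,R_e)$ by $\mathscr C^I$.

We will twice need to fix one code from an ensemble.

**Lemma 1.** *If a randomly chosen code has mean error probability $p$ and mean equivocation $E$ for $W_1$, then some realization has error probability at most $\sqrt p$ and equivocation at least $E-\sqrt p\,nR_1$.*

*Proof.* The realizations with error probability above $\sqrt p$ have total probability at most $\sqrt p$. They therefore contribute at most $\sqrt p\,nR_1$ to $E$. □

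# 3 GMAC with One Confidential Message Set

In this section, we state the capacity-equivocation region, compare it with the inner bound of [3] on an example, and give the proof.

## 3.1 Main Results

**Theorem 1.** *For every GMAC with one confidential message set,*

$$\mathscr C^I=\bigcup_{p(q,u,x_1,x_2)}\left\{\begin{array}{l}(R_0,R_1,R_e):\ R_0\ge0,\ 0\le R_e\le R_1,\\ R_1\le I(Q,U;Y|X_2),\\ R_0+R_1\le I(Q,U,X_2;Y),\\ R_e\le I(U;Y|Q,X_2)-I(U;Y_2|Q,X_2),\\ R_e\le I(Q,U,X_2;Y)-R_0-I(U;Y_2|Q,X_2)\end{array}\right\},\tag{1}$$

*where $(Q,U)\to(X_1,X_2)\to(Y,Y_2)$ is a Markov chain, $|\mathcal Q|\le|\mathcal X_1|+3$ and $|\mathcal U|\le|\mathcal X_1|+2$.*

The results of [3] use distributions of the form $p(q,x_2)p(u|q)p(x_1|u)$. This is no restriction in (1), because $Q$ may be replaced by $(Q,X_2)$ and $U$ by $(U,Q,X_2)$. For such distributions, those results read as follows.

- The inner bound [3, Theorem 1] replaces $I(Q,U;Y|X_2)$ in (1) by $I(U;Y|Q,X_2)$, takes positive parts in the last two bounds, and takes the convex hull.
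- The outer bound [3, Theorem 2] replaces $I(Q,U;Y|X_2)$ by $I(U;Y|X_2,V)$, where $V$ is generated from $Q$ by an arbitrary $p(v|q)$.
- A point $(R_0,R_e,R_e)$ with nonnegative entries lies in $\mathscr C^I$ exactly when it satisfies the last two bounds in (1) for some distribution [3, Theorem 3].

**Remark 1.** *Taking $V$ constant and including $Q$ in $U$ turns the outer bound into (1). The proof below shows that no other $V$ gives more, so the outer bound is always tight.*

## 3.2 An Example

Let $X_2$ be constant and let $X_1=(X',X'')$ be a pair of bits. The destination receives $X'$ without noise, and receives $X''$ through an erasure channel with erasure probability $1/2$. Let $Y_2=X''$. Uniform inputs with $Q=X''$ and $U=X'$ give $(0,3/2,1)\in\mathscr C^I$.

In the inner bound of [3], each distribution gives

$$R_1\le I(U;Y|Q)=I(X_1;Y|Q)-I(X_1;Y|U,Q)\le 3/2.$$

Equality requires $X_1$ to be uniform given $Q$ and to be determined by $(U,Q)$. Then $I(U;Y_2|Q)=1$, so $R_e\le1/2$. A convex combination with $R_1=3/2$ can use only such points. Thus at this rate the inner bound gives only half of the optimal equivocation.

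## 3.3 Proof of Theorem 1

We first bound the cardinalities by Carathéodory's theorem. For each $x_2$, reduce $Q$ while preserving $p(x_1|x_2)$, $H(Y|Q,x_2)$, $I(U;Y|Q,x_2)$ and $I(U;Y_2|Q,x_2)$. Then, for each $(q,x_2)$, reduce $U$ while preserving $p(x_1|q,x_2)$, $H(Y|U,q,x_2)$ and $H(Y_2|U,q,x_2)$. This gives the stated bounds and shows that (1) is closed.

*Proof of the Converse.* In the outer bound of [3], we have

$$I(U;Y|X_2,V)\le I(Q,U,V;Y|X_2)=I(Q,U;Y|X_2).$$

Hence that bound is contained in (1). □

*Proof of the Achievability.* Fix a distribution and a rate $R_0$ for which the constraints in (1) are feasible, and put

$$\begin{aligned}\rho&=\min\{I(Q,U;Y|X_2),\ I(Q,U,X_2;Y)-R_0\},\\ \rho''&=\min\{I(U;Y|Q,X_2),\ I(Q,U,X_2;Y)-R_0\},\\ \rho_e&=\rho''-I(U;Y_2|Q,X_2).\end{aligned}$$

Then $0\le\rho_e\le\rho''\le\rho$. The admissible pairs $(R_1,R_e)$ form the convex hull of $(0,0)$, $(\rho,0)$, $(\rho_e,\rho_e)$ and $(\rho,\rho_e)$. The third point is covered by [3, Theorem 3]. By time sharing, it suffices to achieve the fourth.

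Split $W_1$ into $W'$ and $W''$, of rates $\rho-\rho''$ and $\rho''$. Draw a random superposition codebook with successive layers $x_2^n(w_0)$, $q^n(w_0,w')$ and $u^n(w_0,w',w'')$. User 1 passes the selected words through the memoryless channel $p(x_1|q,u,x_2)$. The rates satisfy

$$\rho''\le I(U;Y|Q,X_2),\qquad \rho\le I(Q,U;Y|X_2),\qquad R_0+\rho\le I(Q,U,X_2;Y).$$

These are the conditions for joint typicality decoding of the three layers [16]. The mean error probability therefore vanishes once all rates are multiplied by any factor $\nu<1$. With $\mathbb C$ denoting the codebook, the mean equivocation is at least

$$\begin{aligned}H(W''|Y_2^n,W_0,W',\mathbb C)&=n\nu\rho''-I(W'';Y_2^n|W_0,W',\mathbb C)\\ &\ge n\nu\rho''-H(Y_2^n|Q^n,X_2^n)+H(Y_2^n|U^n,Q^n,X_2^n)\\ &=n\big(\nu\rho''-I(U;Y_2|Q,X_2)\big).\end{aligned}$$

We apply Lemma 1 and let $\nu\to1$. □

# 4 GMAC with Two Confidential Message Sets

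In this section, we show that Theorem 1 has no analogue once user 2 has a message of its own. We state the results, describe the channels and the idea behind them, and then prove achievability and the converse.

## 4.1 Main Results

**Theorem 2.** *There is an algorithm that, given a Turing machine $\mathsf T$, outputs a deterministic GMAC with constant $Y_1$ and positive integers $r_1,r_2$ with the following properties.*

1. *If $\mathsf T$ halts, then $(0,r_1,r_2)\in\mathcal C_s^{II}$. This point is attained by a code of finite length with zero error and zero leakage.*
2. *If $\mathsf T$ does not halt, then no point of $\mathscr C^{II}$ has both $R_{1,e}\ge r_1-1$ and $R_2\ge r_2-1$.*

**Corollary 1.** *For no constant $c$ is there an algorithm that, given a deterministic GMAC, outputs a finite set of rational points within Hausdorff distance $c$ of $\mathcal C_s^{II}$. The same holds for $\mathscr C^{II}$.*

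*Proof.* Taking $k$ parallel copies of the channel multiplies the region by $k$, and so widens the gap in Theorem 2 to $k$ bits. For $k>2c$, such an algorithm would decide the halting problem. □

**Definition 3.** *A finite-letter formula describes a region as the convex hull of a finite union of sets of the form $\bigcup_p\mathcal R(p)$. Here $p$ ranges over the distributions, with a prescribed factorization, of $k$ channel uses and finitely many auxiliary variables. The set $\mathcal R(p)$ is given by finitely many non-strict rational linear inequalities in the rates and the entropies of $p$. The number $k$ and the sizes of the auxiliary alphabets are computable from the channel.*

**Corollary 2.** *No finite-letter formula gives $\mathcal C_s^{II}$, or $\mathscr C^{II}$, for all deterministic GMACs.*

*Proof.* Suppose that such a formula exists. By Carathéodory's theorem, membership of a rational point is witnessed by at most six rate tuples, together with their weights and distributions. These range over an explicit compact set, and the largest violation of a constraint is a computable continuous function on that set. The point lies outside the region exactly when the minimum of this function is positive, which a grid search eventually detects. By Theorem 2, the non-halting machines could then be enumerated, which is impossible. □

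**Remark 2.** *The secrecy rate region of [3, Corollary 4] is a finite-letter formula, as is seen by applying Carathéodory's theorem to its auxiliaries $U$, $V$ and $Q$ in turn. Hence it is not tight in general, and neither is its $k$-letter extension for any fixed $k$.*

**Remark 3.** *In Theorem 2, user 1 observes nothing, and the code in part 1 has a deterministic encoder at user 2. Both corollaries therefore apply to the model of [4].*

**Remark 4.** *The cardinality bounds in Definition 3 matter. Li [17] describes very general capacity regions by first-order formulas over auxiliaries of unbounded size, and such descriptions are not excluded.*

The construction also gives a result that involves no secrecy. In a *deterministic Z-interference channel*, receiver 1 observes a function of $X_1$ and decodes $W_1$, while receiver 2 observes a function of $(X_1,X_2)$ and decodes $W_2$.

**Theorem 3.** *There is an algorithm that, given $\mathsf T$, outputs a deterministic Z-interference channel and positive integers $r_1,r_2$ with the following properties. If $\mathsf T$ halts, then $(r_1,r_2)$ is achievable with zero error. Otherwise $(r_1-1,r_2-1)$ lies outside the capacity region. Consequently, Corollaries 1 and 2 also hold for this capacity region.*

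## 4.2 Construction and Interpretation of the Channels

**Definition 4.** *A test consists of a finite set $\Gamma$, a ball $\Omega$ of radius at least one about the identity $e$ in the free group on $\Gamma$, and a family $\mathcal P$ of subsets of $\Omega$. An action $\sigma$ assigns a permutation of some $[n]$ to each $\gamma\in\Gamma$, and extends to a homomorphism on the free group. A point $j\in[n]$ passes the test if $\{w\in\Omega:\sigma(w)j=j\}\in\mathcal P$.*

We quote the following deep result.

**Lemma 2.** ([14, Theorems 7.3 and 7.4 and their corollary], [15]) *There is an algorithm that, given $\mathsf T$, outputs a test and a rational $\lambda>0$ with the following properties. If $\mathsf T$ halts, then in some action every point passes. Otherwise, in every action a fraction at least $\lambda$ of the points fail.*

In [14], a test is a distribution over finitely many challenges, each of which examines whether finitely many words fix the point. To obtain the form above, let $\Omega$ contain all of these words, and let $\mathcal P$ consist of the subsets that pass every challenge of positive probability. This preserves perfect actions and can only increase the probability of failure.

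Fix the test and $\lambda$, and put $t=|\Omega|$. Let $\mathcal S$ be the alphabet of all letters $(x_w,y_w,\kappa_w)_{w\in\Omega}$, with bits $x_w,y_w$ and colors $\kappa_w\in[t]$, such that

$$\{w:\kappa_w=\kappa_e\}\in\mathcal P,\qquad\text{and}\qquad x_w=x_e\ \text{ whenever }\kappa_w=\kappa_e.\tag{2}$$

If $\mathcal S$ is empty, then no point can pass, so $\mathsf T$ does not halt; we then output a channel with constant outputs and $r_1=r_2=2$. Otherwise $|\mathcal S|\ge4$. Let $g:\mathcal S\to\mathbb F_2^2$ return $(x_e,y_e)$. For $q\in[t]$, let $z_{w,q}$ equal $x_w$ if $\kappa_w=q$, and $y_w$ otherwise.

A *link* is a pair of functions from $\mathcal S$ to $\mathbb F_2$. We use the following links, and number them $(\alpha_c,\beta_c)$, $c\in[m]$, in the order listed:

- (L1) $(\mathbf 1\{\kappa_w=q\},\,0)$, for $w\in\Omega$ and $q\in[t]$;
- (L2) $(x_e,x_w)$ and $(y_e,y_w)$, for $w\in\Omega\setminus\{e\}$;
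- (L3) $(x_w+y_e,\ x_{w\gamma}+y_\gamma)$, for $\gamma\in\Gamma$ and $w,w\gamma\in\Omega$;
- (L4) $(z_{e,q},z_{w,q})$, for $w\in\Omega$ and $q\in[t]$.

**Definition 5.** *Link $c$ is aligned on a set $\mathcal A\subseteq\mathcal S^n$ if there is a permutation $\pi$ of $[n]$ such that $\beta_c(s)+\alpha_c(s)\circ\pi$ is the same vector for all $s\in\mathcal A$.*

We next fix the parameters. Let $C$ be the absolute constant in Lemma 3 below, and define

$$\epsilon_1=6\epsilon,\qquad \epsilon_{c+1}=\epsilon_c+C\epsilon_c^{1/4},\qquad \delta=\epsilon_{m+1}.$$

Since $\delta\to0$ as $\epsilon\to0$, we can compute a rational $\epsilon\in(0,1]$ and an integer $N$ such that

$$10t^2\delta<\lambda,\qquad N\ge(1+\log|\mathcal S|)/\epsilon.\tag{3}$$

Repeat link $c$ exactly $N^{m+1-c}$ times, and let $K$ be the total number of copies. Listing their first and second components gives maps $\alpha,\beta:\mathcal S\to\mathbb F_2^K$. For an array $A=(A_{k,0},A_{k,1})_{k\in[K]}$ of $2K$ bits and $a\in\mathbb F_2^K$, write $A[a]=(A_{k,a_k})_{k\in[K]}$ for the bits that $a$ selects.

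*The interference channel.* User 1 sends two arrays $A,B\in\mathbb F_2^{2K}$. User 2 sends $S\in\mathcal S$ and $D\in\mathbb F_2^K$. Receiver 1 observes $A$, and receiver 2 observes

$$G=\big(g(S),\ D+A[\alpha(S)],\ B[\beta(S)]\big).\tag{4}$$

The target rates are $(r_1,r_2)=(2K,\,K+2)$.

*The GMAC.* Let $L=2^{4K}$. In addition to the inputs above, user 1 sends $M=(M_1,\dots,M_L)$ with $M_l\in\mathbb F_2^{2K}$, and user 2 sends $J\in[L]$. The output $Y_1$ is constant, and

$$Y=(G,M,J),\qquad Y_2=M_J+A.\tag{5}$$

The target rates are $(r_1,r_2)=(2KL,\,5K+2)$.

We prove the theorems for these channels with a gap of $\epsilon/4$ in place of one bit. The algorithm outputs $\lceil8/\epsilon\rceil$ parallel copies of the channel, with the target rates scaled accordingly. The gap is then at least two bits, which leaves room for taking the closure.

The intuition is as follows. In the GMAC, user 1 must randomize $A$ to hide $M_J$; in the interference channel, $A$ carries its message. In both cases $A$ jams the data $D$. User 1 can undo the jamming by sending a copy of $A$ in $B$, permuted in time. It does not know $S$, however, so the copy helps only if the selectors $\beta(S)$ are a matching permutation of $\alpha(S)$. A good code must therefore contain permutations of its time indices. Links (L2) and (L3) make these permutations compose as in a group action. Links (L1) and (L4) make the colors record which words fix each index, and (2) then imposes the test. The very different numbers of copies allow the converse to treat the links one at a time.

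## 4.3 Proof of the Achievability for Theorems 2 and 3

Suppose that $\mathsf T$ halts, and let $\sigma$ be an action on $[n]$ in which every point passes. Join $j$ to each $\sigma(w)j\ne j$, $w\in\Omega$. Since $\Omega=\Omega^{-1}$, this graph has degree at most $t-1$, so it has a proper coloring $\kappa:[n]\to[t]$. For each $x,y\in\mathbb F_2^n$, form the sequence with components

$$x_w=x\circ\sigma(w),\qquad y_w=y\circ\sigma(w),\qquad \kappa_w=\kappa\circ\sigma(w).$$

We have $\kappa_w(j)=\kappa_e(j)$ exactly when $\sigma(w)j=j$, so every letter satisfies (2). Let $\mathcal A$ be the set of these $2^{2n}$ sequences. Every link is aligned on $\mathcal A$: take the identity for (L1), $\sigma(w)$ for (L2) and (L4), and $\sigma(\gamma)$ for (L3).

Let user 2 send a sequence $s\in\mathcal A$ and an arbitrary $D^n$. If copy $k$ belongs to a link with $\beta_c(s)=\alpha_c(s)\circ\pi+v$ on $\mathcal A$, then user 1 sets

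$$B_{k,b}(j)=A_{k,\,b+v(j)}(\pi j),\qquad b\in\mathbb F_2,\ j\in[n].$$

In copy $k$, the bit of $B$ selected at time $j$ now equals the bit of $A$ selected at time $\pi j$. Hence $G^n$ determines $D^n$. It also determines $s$, since $g(s)=(x,y)$. User 2 thus conveys $K+2$ bits per channel use without error, whatever $A^n$ is.

In the interference channel, user 1 takes $A^n=W_1$. In the GMAC, it takes $M^n=W_1$ and draws $A^n$ uniformly, while user 2 places another $4K$ bits per use in $J^n$. Then $Y_2^n$ is uniform and independent of $(W_1,W_2,X_2^n)$, so nothing leaks to user 2. Nothing leaks to user 1 because $Y_1$ is constant. Repeating this block code gives the target rates. □

## 4.4 Proof of the Converse for Theorems 2 and 3

Consider codes of growing length with vanishing error probability and $R_2\ge r_2-\epsilon/4$. For the GMAC assume $R_{1,e}\ge r_1-\epsilon/4$, and for the interference channel assume $R_1\ge r_1-\epsilon/4$. In five steps, we construct an action in which a fraction less than $\lambda$ of the points fail. By Lemma 2, this implies that $\mathsf T$ halts.

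By Lemma 1 we may fix the value of $W_0$, so that $(W_1,X_1^n)$ is independent of $(W_2,X_2^n)$. From now on we omit the superscript $n$ from channel variables.

**Step 1: Two Information Inequalities**

We show that for large $n$ there is a variable $V$, with $(A,B,V)$ independent of $(S,D)$, such that

$$H(A|V)+I(V,S,D;G)\ge(3K+2-\epsilon)n,\tag{6}$$

$$I(S,D;G|V)\ge Kn.\tag{7}$$

For the interference channel, take $V$ constant. Fano's inequality gives $nR_1\le H(A)+o(n)$ and $nR_2\le I(S,D;G)+o(n)$, and both claims follow.

For the GMAC, take $V=(W_1,M)$, and note the Markov chain $(W_2,J)\to(V,S,D)\to G$. Fano's inequality gives

$$nR_2-o(n)\le I(W_2;J,G|V)\le 4Kn+I(S,D;G|V),$$

which proves (7). Furthermore,

$$\begin{aligned}n(R_{1,e}+R_2)-o(n)&\overset{(a)}\le I(W_1,W_2;M,J,G)-I(W_1;Y_2|J)\\ &\overset{(b)}\le I(W_1;M)+H(J)+I(V,S,D;G)-I(W_1;Y_2|J)\\ &\overset{(c)}\le H(M)+H(J)+I(V,S,D;G)-I(V;Y_2|J)\\ &\overset{(d)}=H(M)+H(J)-H(Y_2|J)+H(A|V)+I(V,S,D;G).\end{aligned}\tag{8}$$

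Here $(a)$ uses Fano's inequality and bounds the equivocation by $H(W_1|Y_2,J)$. Step $(b)$ uses the independence of the users and the Markov chain. Step $(c)$ uses $I(V;Y_2|J)\le I(W_1;Y_2|J)+H(M|W_1)$, and $(d)$ uses $H(Y_2|V,J)=H(A|V)$.

We now bound $H(Y_2|J)$ from below. Put $\Delta_M=2KLn-H(M)$ and $\Delta_J=4Kn-H(J)$, both nonnegative. Order the symbols $M_l(i)$ lexicographically in $(i,l)$, and define

$$\mu_{i,l}=2K-H\big(M_l(i)\,\big|\,A,\text{ all preceding symbols of }M\big)\in[0,2K].$$

By the chain rule, $\sum_{i,l}\mu_{i,l}=2KLn-H(M|A)\le\Delta_M+2Kn$. Since $J$ is independent of $(M,A)$,

$$H(Y_2|J)\ge H(M_J|A,J)\ge2Kn-\sum_i\mathrm E\,\mu_{i,J(i)}.$$

The log-sum inequality and the bound $2^\mu\le1+2^{2K}\mu\ln2$ on $[0,2K]$ give

$$\mathrm E\,\mu_{i,J(i)}+H(J(i))\le\log\sum_l2^{\mu_{i,l}}\le4K+2^{-2K}\sum_l\mu_{i,l}.$$

We sum over $i$ and use $2K\,2^{-2K}\le1/K\le1/N$ to obtain

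$$H(Y_2|J)\ge2Kn-\Delta_J-\Delta_M-n/N.$$

Thus $H(M)+H(J)-H(Y_2|J)\le(2KL+2K+1/N)n$. By (8), the left side of (6) is at least $(3K+2-\epsilon/2-1/N)n-o(n)$. Since $1/N\le\epsilon/3$ by (3), this proves (6).

For the remaining steps, fix one $n\ge1/\epsilon$ for which (6) and (7) hold.

**Step 2: A Distance Inequality**

For a fixed $s\in\mathcal S^n$, let $A_s=A[\alpha(s)]$ and $B_s=B[\beta(s)]$. Each consists of $Kn$ bits. Define the nonnegative numbers

$$\theta_1(s)=Kn-H(A|A_s,V)+H(B_s|A_s,V),\qquad \theta_2(s)=H(A_s|B_s,V).$$

Let $s,s'\in\mathcal S^n$. Of the $Kn$ positions of $A$ not selected by $s$, exactly $d(\alpha(s),\alpha(s'))$ are selected by $s'$. Therefore

$$\begin{aligned}H(A|A_s,V)-Kn+d(\alpha(s),\alpha(s'))&\le H(A_{s'}|A_s,V)\\ &\le H(B_s|A_s,V)+H(B_{s'}|B_s)+H(A_{s'}|B_{s'},V).\end{aligned}$$

Since $H(B_{s'}|B_s)\le d(\beta(s),\beta(s'))$, we obtain

$$d(\alpha(s),\alpha(s'))-d(\beta(s),\beta(s'))\le\theta_1(s)+\theta_2(s').\tag{9}$$

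We next bound the means of $\theta_1$ and $\theta_2$. We have $H(G)\le H(g(S))+2Kn$. Independence gives

$$H(G|V,S,D)=\sum_s p(s)H(A_s,B_s|V)=H(A|V)-Kn+\mathrm E\,\theta_1(S).$$

Hence (6) implies

$$\big[2n-H(g(S))\big]+\mathrm E\,\theta_1(S)\le\epsilon n.\tag{10}$$

Given $S=s$, the variable $D$ is independent of $(A_s,B_s,V)$, so

$$I(D;G|V,S=s)=I(D;D+A_s|B_s,V,S=s)\le Kn-\theta_2(s).$$

Hence (7) implies $\mathrm E\,\theta_2(S)\le H(S)\le n\log|\mathcal S|$.

By (3) and (10), the mean of $\theta_1(S)+\theta_2(S)$ is at most $\epsilon Nn$. The event that this sum is at most $2\epsilon Nn$ thus has probability at least $1/2$. Replace the law of $S$ by its conditional law on this event. The deficit $2n-H(g(S))$ is then at most $2(\epsilon n+1)$, so

$$H(g(S))\ge(2-4\epsilon)n.\tag{11}$$

By (9), any two sequences $s,s'$ in the new support satisfy

$$\sum_{c=1}^mN^{m+1-c}\big[d(\alpha_c(s),\alpha_c(s'))-d(\beta_c(s),\beta_c(s'))\big]\le4\epsilon Nn.\tag{12}$$

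**Step 3: Rigidity of a Single Link**

We use two standard results.

- *Marton's inequality* [18]. A random $a\in\mathbb F_2^n$ with $H(a)\ge(1-\tau)n$ can be coupled with a uniform $u$ so that $\mathrm E\,d(a,u)\le\sqrt\tau\,n$.
- *The Friedgut–Kalai–Naor theorem* [19]; see also [20, Section 2.5]. If $f:\mathbb F_2^n\to\{\pm1\}$ has Fourier weight at least $1-\eta$ on level one, then it agrees with some $\pm(-1)^{u(i)}$ except on a fraction $O(\eta)$ of the inputs.

All constants implied in this step are absolute.

**Lemma 3.** *There is an absolute integer constant $C\ge2$ with the following property. Let $(a,b)$ be a random pair of vectors in $\mathbb F_2^n$ with $H(a)\ge(1-\tau)n$. Suppose that $d(a',a'')\le d(b',b'')+\tau n$ for any two pairs $(a',b')$ and $(a'',b'')$ in its support. Then $H(b+a\circ\pi)\le C\tau^{1/4}n$ for some permutation $\pi$ of $[n]$.*

*Proof.* We may assume $\tau\le1$. Couple $(a,b)$ with a uniform $u$ by Marton's inequality. Given any pair $(u,u')$ with uniform marginals, generate $(a,b)$ from $u$ and $(a',b')$ from $u'$, independently, by the conditional law of this coupling. The triangle inequality gives

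$$\mathrm E\,d(u,u')\le\mathrm E\,d(b,b')+3\sqrt\tau\,n.\tag{13}$$

Let $\phi_j(u)=\mathrm E[(-1)^{b(j)}|u]$, and let $1-\eta_j$ be its Fourier weight on level one. First obtain $u'$ by flipping each bit of $u$ independently with probability $3/4$. Since $(-1/2)^k\ge-1/8$ for $k\ne1$, and the total weight of $\phi_j$ is at most one,

$$\Pr\{b(j)\ne b'(j)\}=\frac12-\frac12\sum_{F\subseteq[n]}\Big(-\frac12\Big)^{|F|}\hat\phi_j(F)^2\le\frac34-\frac{3\eta_j}{16}.$$

Here $\mathrm E\,d(u,u')=3n/4$, so (13) yields $\sum_j\eta_j\le16\sqrt\tau\,n$.

Let $f_j\in\{\pm1\}$ be the sign of $\phi_j$. Since $|\phi_j|\le1$ and $\mathrm E\,\phi_j^2\ge1-\eta_j$,

$$\Pr\{(-1)^{b(j)}\ne f_j(u)\}=\tfrac12(1-\mathrm E|\phi_j|)\le\tfrac12\eta_j,\qquad \mathrm E(f_j-\phi_j)^2\le\eta_j.$$

The squared $L^2$ distance from $\phi_j$ to its level-one part is also at most $\eta_j$. Thus $f_j$ has weight at least $1-4\eta_j$ on level one. Applying the Friedgut–Kalai–Naor theorem to each $f_j$ gives a map $\psi:[n]\to[n]$ and a fixed vector $v$ such that

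$$\mathrm E\,d(b,\ u\circ\psi+v)=O(\sqrt\tau\,n).\tag{14}$$

Next obtain $u'$ by flipping exactly the bits of $u$ outside the image of $\psi$. Then $u'\circ\psi=u\circ\psi$, so (14) gives $\mathrm E\,d(b,b')=O(\sqrt\tau\,n)$. By (13), the image of $\psi$ misses only $O(\sqrt\tau\,n)$ indices. Changing that many values of $\psi$ turns it into a permutation $\pi$, and then

$$\mathrm E\,d(b,\ a\circ\pi+v)=O(\sqrt\tau\,n).$$

A random binary vector of mean weight $pn$ has entropy at most $nh(p)\le2n\sqrt p$, where $h$ is the binary entropy function. The lemma follows. □

**Step 4: Alignment of All Links**

We condition $S$ once for each link, in order. Before stage $c$, links $1,\dots,c-1$ are aligned on the support of $S$, and $H(g(S))\ge(2-\epsilon_c)n$. This holds for $c=1$ by (11). Conditioning only shrinks the support, so (12) holds throughout.

At stage $c$, the terms of (12) with index below $c$ vanish exactly, because those links are aligned. The terms with index above $c$ sum to at least $-2N^{m-c}n$. Dividing by $N^{m+1-c}$ gives, on the support,

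$$d(\alpha_c(s),\alpha_c(s'))-d(\beta_c(s),\beta_c(s'))\le(4\epsilon+2/N)n\le\epsilon_cn.\tag{15}$$

We claim that for some permutation $\pi$, the variable $Z=\beta_c(S)+\alpha_c(S)\circ\pi$ satisfies $H(Z)\le C\epsilon_c^{1/4}n$.

*Case 1.* The link is of type (L1). Then $\beta_c=0$, and (15) confines $\alpha_c(S)$ to a Hamming ball of radius $\epsilon_cn$. Its entropy is at most $\min\{1,2\sqrt{\epsilon_c}\}\,n$, so the identity permutation suffices.

*Case 2.* The link is of another type. On the support, $\alpha_c(s)$ is then the image of $g(s)=(x_e,y_e)$ under a fixed surjective affine map $\mathbb F_2^{2n}\to\mathbb F_2^n$. For (L2) this is immediate. For (L3), $x_w$ is already a fixed permutation of $x_e$ plus a constant. For (L4), the color sequences are already constant. It follows that

$$H(\alpha_c(S))\ge H(g(S))-n\ge(1-\epsilon_c)n,$$

and Lemma 3 proves the claim.

Since $H(g(S)|Z)\ge H(g(S))-H(Z)$, some value of $Z$ leaves $g(S)$ with conditional entropy at least $(2-\epsilon_{c+1})n$. Conditioning on this value aligns link $c$ and completes the stage. After $m$ stages, the support is a set $\mathcal A$ on which all links are aligned, and

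$$|g(\mathcal A)|\ge2^{(2-\delta)n}.\tag{16}$$

**Step 5: Recovery of the Action**

By (L1), all members of $\mathcal A$ have the same color sequences $\kappa_w$. Let $\pi_w$ be the permutation that aligns $(x_e,x_w)$, with $\pi_e$ the identity. Define an action by letting $\sigma(\gamma)$ be the permutation that aligns $(y_e,y_\gamma)$.

For $s,s'\in\mathcal A$, write $(\xi,\zeta)=g(s)+g(s')$. The $x_w$ components of $s$ and $s'$ differ by $\xi\circ\pi_w$, and their $y_\gamma$ components differ by $\zeta\circ\sigma(\gamma)$. Hence $(\xi,\zeta)$ solves each of the following linear systems, whose equations are indexed by $j$.

(i) For an (L3) link with aligning permutation $\pi$, and all $j$,

$$\xi(\pi_{w\gamma}j)+\zeta(\sigma(\gamma)j)=\xi(\pi_w\pi j)+\zeta(\pi j).$$

This is a formal identity only if $\pi_{w\gamma}j=\pi_w\sigma(\gamma)j$.

(ii) For an (L4) link with aligning permutation $\pi$, and all $j$ with $\kappa_w(j)=q$,

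$$\xi(\pi_wj)=\begin{cases}\xi(\pi j),&\kappa_e(\pi j)=q,\\ \zeta(\pi j),&\text{otherwise.}\end{cases}$$

This is a formal identity only if $\kappa_e(\pi_wj)=\kappa_w(j)$.

(iii) For a word $w$, and all $j$ with $\kappa_w(j)=\kappa_e(j)$, condition (2) gives $\xi(\pi_wj)=\xi(j)$. This is a formal identity only if $\pi_wj=j$.

By (16), each system has rank at most $\delta n$. Within one system, each equation involves at most four unknowns, and each unknown occurs in at most two equations. Among the equations that are not formal identities, we can therefore greedily choose at least one fifth with pairwise disjoint sets of unknowns. These are linearly independent. Consequently, all but at most $5\delta n$ equations of each system are formal identities.

By (i), $\pi_{w\gamma}$ and $\pi_w\sigma(\gamma)$ differ at no more than $5\delta n$ points. The same is then true of $\pi_{w\gamma}\sigma(\gamma)^{-1}$ and $\pi_w$. Each reduced word in $\Omega$ has length at most $t-1$ and has all of its prefixes in $\Omega$. By induction on the length, $\pi_w$ and $\sigma(w)$ differ at no more than $5(t-1)\delta n$ points.

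For each $w$, the $t$ systems in (ii) and the system in (iii) exclude at most $5(t+1)\delta n$ further points. Thus all but $10t^2\delta n$ points $j$ satisfy, for every $w\in\Omega$,

$$\kappa_w(j)=\kappa_e(\sigma(w)j),\qquad\text{and}\qquad \kappa_w(j)=\kappa_e(j)\ \Longrightarrow\ \sigma(w)j=j.$$

For such a point,

$$\{w\in\Omega:\sigma(w)j=j\}=\{w\in\Omega:\kappa_w(j)=\kappa_e(j)\},$$

and this set belongs to $\mathcal P$ by (2). The fraction of points that fail is therefore at most $10t^2\delta<\lambda$. This completes the proof of Theorems 2 and 3. □

# 5 Conclusions

We have determined the capacity-equivocation region of every GMAC with one confidential message set, and have shown that with two message sets no algorithm approximates even the secrecy capacity region. The obstruction is already present in deterministic channels where only one user eavesdrops, and in the deterministic Z-interference channel. On these channels, a code can approach the target rates only if its time indices carry a nearly perfect strategy for a subgroup test.

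The alphabets in our reduction grow with the Turing machine. The results therefore leave open the computability of the region for fixed small alphabets, and for special classes such as degraded or Gaussian GMACs with two confidential message sets.

# References

[1] A. D. Wyner, "The wire-tap channel," *Bell Syst. Tech. J.*, vol. 54, 1975.

[2] I. Csiszár and J. Körner, "Broadcast channels with confidential messages," *IEEE Trans. Inf. Theory*, vol. 24, 1978.

[3] Y. Liang and H. V. Poor, "Generalized multiple access channels with confidential messages," arXiv:cs/0605014, whose numbering we use. Journal version: *IEEE Trans. Inf. Theory*, vol. 54, 2008.

[4] R. Liu, I. Marić, R. D. Yates and P. Spasojević, "The discrete memoryless multiple access channel with confidential messages," *Proc. IEEE ISIT*, 2006; arXiv:cs/0605005.

[5] B. Dai, A. J. Han Vinck, Z. Zhuang and Y. Luo, "Information-theoretical security for several models of multiple-access channel," arXiv:1208.1697.

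[6] Y. Liang, A. Somekh-Baruch, H. V. Poor, S. Shamai and S. Verdú, "Cognitive interference channels with confidential messages," arXiv:0710.2018.

[7] J. Körner, "The concept of single-letterization in information theory," in *Open Problems in Communication and Computation*, Springer, 1987.

[8] C. Nair, L. Xia and M. Yazdanpanah, "Sub-optimality of Han–Kobayashi achievable region for interference channels," *Proc. IEEE ISIT*, 2015.

[9] M. Huang, Y. Liu and Y. Liu, "Sub-optimality of Marton's inner bound for the two-receiver broadcast channel," arXiv:2608.19869.

[10] D. Elkouss and D. Pérez-García, "Memory effects can make the transmission capability of a communication channel uncomputable," *Nature Communications*, vol. 9, 2018.

[11] M. Agarwal, "Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels," arXiv preprint, 2018.

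[12] C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," *IEEE Trans. Inf. Theory*, vol. 69, 2023.

[13] L. Kühne and G. Yashfe, "On entropic and almost multilinear representability of matroids," arXiv:2206.03465.

[14] L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, "The Aldous–Lyons conjecture I: Subgroup tests," arXiv:2408.00110.

[15] L. Bowen, M. Chapman and T. Vidick, "The Aldous–Lyons conjecture II: Undecidability," arXiv:2501.00173.

[16] A. El Gamal and Y.-H. Kim, *Network Information Theory*, Cambridge University Press, 2011.

[17] C. T. Li, "First-order theory of probabilistic independence and single-letter characterizations of capacity regions," arXiv:2108.07324.

[18] K. Marton, "A simple proof of the blowing-up lemma," *IEEE Trans. Inf. Theory*, vol. 32, 1986.

[19] E. Friedgut, G. Kalai and A. Naor, "Boolean functions whose Fourier transform is concentrated on the first two levels," *Adv. Appl. Math.*, vol. 29, 2002.

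[20] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
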